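\documentclass[12pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{tha1}{Theorem A1}
\newtheorem*{tha2}{Theorem A2}
\newtheorem*{thb1}{Theorem B1}
\newtheorem*{thb2}{Theorem B2}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The cohomological equation in higher dimension]
{The cohomological equation on translation manifolds\\ and for billiards in polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Cohomological equation, invariant distributions, translation manifolds, polyhedral billiards}

\maketitle
\tableofcontents

\section{Introduction}

We solve the cohomological equation for translation flows in \emph{arbitrary dimension}. On every compact translation manifold of dimension $n$, in almost all directions, invariant distributions are the only obstructions and solutions lose $n-1+\epsilon$ Sobolev derivatives. This is the loss for linear flows on the $n$-torus, so no better general bound is possible. The result applies to the billiard flow in every rational polyhedron.

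The obstructions behave differently than on surfaces, where there are finitely many of each order. For $n\geq 3$ we prove that, on every translation manifold other than a torus, there are \emph{infinitely many} independent obstructions of order $n/2+\epsilon$. We also treat irrational tables. In particular, the billiard flow in \emph{every convex polyhedron of $\R^3$} is stable in almost all directions, with no arithmetic condition on the angles.

A flow is \emph{stable} in the sense of Katok \cite{Ka} if every smooth function annihilated by all invariant distributions is the derivative along the flow of a smooth function. This property is the starting point for the study of time changes and of smooth conjugacies. Forni \cite{F97} proved it for translation surfaces in almost all directions. In \cite{F07} he obtained a loss of $3+\epsilon$ derivatives on every surface by harmonic analysis, and of $1+\epsilon$ on almost every surface by renormalization. The renormalization approach to the equation is due to Marmi, Moussa and Yoccoz \cite{MMY} and was refined in \cite{MY}, \cite{FMM}, \cite{MUY}. By the theorem of Chaika and Eskin \cite{CE} it can be applied to individual surfaces. Pseudo-Anosov directions were treated in \cite{FGL}. Recently Forni and Moll \cite{FM} proved stability for geodesic flows on flat surfaces with Diophantine holonomy.

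All of this work is two-dimensional. In higher dimension no substitute for the Teichm\"uller flow is known. Equidistribution has been studied for polycubes and prisms \cite{BCY1}, \cite{BCY2}, and the twisted equation of \cite{F20} covers products of a surface with a circle. We know of no earlier result on the cohomological equation for general translation manifolds or polyhedra.

\smallskip
A \emph{translation manifold} $M$ of dimension $n\geq2$ is obtained from finitely many compact convex $n$-dimensional polytopes $P_1,\dots,P_J\subset\R^n$ by gluing their facets in pairs by translations. Paired facets must have opposite outward normals, and $M$ must be connected. Faces of codimension two are called \emph{ridges}. The total angle around a ridge is a multiple of $2\pi$, and the ridge is \emph{singular} if this angle exceeds $2\pi$. If no ridge is singular, $M$ is a flat torus. Other examples are polycubes, products of translation surfaces, and unfoldings of \emph{rational polyhedra}, those for which the linear parts of the reflections in the facets generate a finite group.

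Each $a\in\R^n$ defines a constant vector field $X_a$. We study the equation
\[
X_\theta u=f,\qquad \theta\in S^{n-1}.
\]
Let $C^\infty(M)$ be the space of functions which are smooth on each closed polytope and which match, with all their derivatives, across paired facets. For $s\geq 0$ let $H^s(M)$ be its completion for the norm given by $|u|_s^2=\sum_j\|u\|^2_{H^s(P_j)}$, and let $H^{-s}(M)$ be the dual space. For $n=2$ and integer $s$ these are the weighted Sobolev spaces of \cite{F07}. The \emph{invariant distributions} of order at most $s$ form the space
\[
\mathcal I^s_\theta(M):=\{\mathcal D\in H^{-s}(M)\mid \mathcal D(X_\theta v)=0\text{ for all }v\in C^\infty(M)\}.
\]
In \S\ref{ss:sol} we prove

\begin{tha1}
Let $M$ be any translation manifold of dimension $n\geq2$. Let $k\in\N$ and let
\[
s>k+\frac n2,\qquad 0\leq r<k+1-\frac n2 .
\]
For almost all $\theta\in S^{n-1}$ there is a constant $C_{r,s}(\theta)$ with the following property. If $f\in H^s(M)$ is annihilated by $\mathcal I^s_\theta(M)$, then $X_\theta u=f$ has a solution $u\in H^r(M)$ with
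\[
|u|_r\leq C_{r,s}(\theta)\,|f|_s .
\]
The set of directions where $C_{r,s}(\theta)>L$ has measure $O(1/L)$. Moreover, for almost all $\theta$ the flow of $X_\theta$ is stable.
\end{tha1}

The difference $s-r$ can be taken arbitrarily close to $n-1$. On the torus the conclusion is false whenever $s-r<n-1$. For $s>3n/2$ the solution can be taken continuous, so the ergodic integrals of $f$ are uniformly bounded. The obstructions are counted in \S\ref{ss:iso}:

\begin{tha2}
Let $M$ be a translation manifold of dimension $n\geq3$ with a singular ridge. For almost all $\theta\in S^{n-1}$:
\begin{enumerate}
\item the space $\mathcal I^s_\theta(M)$ is infinite dimensional for every $s>n/2$;
\item the functions $f\in C^\infty(M)$ for which $X_\theta u=f$ has a continuous solution form a subspace of infinite codimension.
\end{enumerate}
\end{tha2}

\smallskip
Now let $P\subset\R^n$ be any convex polytope. For a facet $F$ let $\rho_F$ be the linear part of the reflection in $F$, and let $G\subset O(n)$ be the closed group generated by the $\rho_F$. The billiard flow has generator $v\cdot\nabla_x$ and preserves each set $P\times G\theta$. Smooth functions on this set are required to respect the reflection law to all orders (see \S\ref{ss:frames}). Finite groups $G$ are covered by Theorem A1. For the opposite case, which is that of almost every simplex, we prove in \S\ref{ss:dense}

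\begin{thb1}
Let $n\geq3$ and suppose that $G=O(n)$. For every $k\in\N$ there is a constant $C_k$ such that all smooth functions $u$ of zero average on $P\times S^{n-1}$ satisfy
\[
|u|_k\leq C_k\,|v\cdot\nabla_xu|_{k+2}.
\]
Hence the billiard flow is stable, with a loss of at most two derivatives.
\end{thb1}

In dimension three only right prisms remain. They are treated in \S\ref{ss:prisms}, which gives

\begin{thb2}
For every convex polyhedron $P\subset\R^3$ and almost all $\theta\in S^2$, the billiard flow on $P\times G\theta$ is stable.
\end{thb2}

\smallskip
The proof of Theorem A1 starts from an idea of \cite{F97}: the Cauchy--Riemann operators of a flat plane define a partial isometry, whose resolvent inverts the directional derivatives. We apply it along each great circle of directions. The finite dimensionality arguments of \cite{F97}, \cite{F07} are no longer available, so we work only with a priori estimates. The exponent $n-1$ comes from bounding the resolvent between two Hilbert--Schmidt operators at once. Boundary values of such operators are classical in scattering theory \cite{BE}, \cite{Na}, and we include a short proof of the bound we need.

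For Theorem A2 we show that some plane section of $M$ has a handle, and that coboundaries are isotropic for the intersection form on plane sections. Isotropy arguments are standard on surfaces, and intersections in leaves were used to study leafwise cohomology in \cite{AH}. Theorems B1 and B2 use the Fourier method of Guillemin and Kazhdan \cite{GK} and the Pestov identity, in the spirit of \cite{PSU} and \cite{FM}.

We point out what is not proved. The loss $n-1+\epsilon$ is reached at orders $s$ just above $n/2+\N$; at the orders in between Theorem A1 gives $n+\epsilon$. We do not claim that $n-1$ is optimal for each individual manifold. We obtain no rate of equidistribution for functions that are not coboundaries. Infinite reducible groups $G$ are not treated for $n\geq4$.

\section{Sobolev spaces on translation manifolds}

Functions are real valued unless complex coefficients appear. We write $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ for the inner product and norm of $L^2$, and $X^\alpha$ for iterated coordinate derivatives.

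\subsection{The singular set}
Let $\Sigma\subset M$ be the union of the ridges. Then $M\setminus\Sigma$ is a connected oriented flat manifold. If we turn around a ridge, passing from each polytope to the next, we return after finitely many steps to the same ridge of the same polytope. The gluing translations used add up to zero, since their sum maps a compact set to itself. The dihedral angles add up to $2\pi m$, where the integer $m\geq 1$ is a winding number.

Let $d(x)$ be the distance from $x$ to $\Sigma$ in the length metric of $M$. Then
\begin{equation}\label{eq:tube}
\operatorname{vol}\{d\leq\delta\}=O(\delta^2).
\end{equation}
Indeed, a path of length at most $\delta$ from $x$ to $\Sigma$ meets a first facet $F$, and also a second facet $F'$ of one of the polytopes adjacent to $F$. For small $\delta$ this places $x$ within $O(\delta)$ of $F\cap F'\subset\partial F$.

In the divergence theorem the contributions of paired facets cancel. So the operators $X_a$ are skew-symmetric on $C^\infty(M)$, and they commute. It follows that
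\begin{equation}\label{eq:comm}
\ip{X_au}{X_bv}=\ip{X_bu}{X_av}\qquad\text{for all }a,b\in\R^n.
\end{equation}
This identity also holds for Lipschitz functions $u,v$ on $M$. If $u$ vanishes near $\Sigma$ it follows by mollifying $u$. In general we multiply $u$ by a cut-off function $\chi(d/\delta)$, which by \eqref{eq:tube} changes $\nabla u$ by $O(\delta)$ in $L^1$.

\subsection{Sobolev norms}
For $t\in\R$, the space $H^t(P_j)$ consists of the restrictions of elements of $H^t(\R^n)$ to the interior of $P_j$, with the quotient norm. For $\sigma\geq0$ let $\mathcal H^\sigma:=\bigoplus_jH^\sigma(P_j)$, with the norm $|\cdot|_\sigma$. For $g\in L^2(M)$ we set
\[
|g|_{-\sigma}:=\sup\{|\ip gh|\mid h\in\mathcal H^\sigma,\ |h|_\sigma\leq1\}.
\]
Extension by zero shows that $\|g\|_{H^{-\sigma}(P_j)}\leq|g|_{-\sigma}$. We write $|\nabla u|_{-\sigma}:=\max_i|X_{e_i}u|_{-\sigma}$.

\begin{lemma}\label{lem:HS}
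For $\sigma>n/2$ the inclusion $\mathcal H^\sigma\to L^2(M)$ is Hilbert--Schmidt.
\end{lemma}

\begin{proof}
On each polytope it factors through the inclusion $H^\sigma\to L^2$ on a large torus, and $\sum_{\xi\in\Z^n}(1+|\xi|)^{-2\sigma}<\infty$.
\end{proof}

\begin{lemma}\label{lem:poincare}
Let $k\in\N$ and $0\leq\sigma\leq k+1$. For all $u\in C^\infty(M)$ of zero average,
\[
|u|_{k+1-\sigma}\leq C\sum_{|\alpha|\leq k}|\nabla X^\alpha u|_{-\sigma}.
\]
\end{lemma}

\begin{proof}
Let $A$ be the sum on the right. Choose smooth functions $\vartheta_j$ of integral one, supported in the interior of $P_j$. Since $P_j$ is convex, by \cite[\S3]{CM} there is an operator $R$, bounded from $H^t(P_j)^n$ to $H^{t+1}(P_j)$ for every real $t$, such that $R\nabla w=w-\int\vartheta_jw$. Thus
\[
\|w\|_{H^{t+1}(P_j)}\leq C\Bigl(\|\nabla w\|_{H^t(P_j)}+\Bigl|\int\vartheta_jw\Bigr|\Bigr).
\]
Let $c_j:=\int\vartheta_ju$. Iterating this inequality $k+1$ times gives
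\[
\|u-c_j\|_{H^{k+1-\sigma}(P_j)}\leq CA .
\]
As $M\setminus\Sigma$ is connected, $\vartheta_j-\vartheta_1$ is the divergence of a smooth vector field with compact support in $M\setminus\Sigma$. Hence $|c_j-c_1|\leq CA$, and so $|u-c_1|_{k+1-\sigma}\leq CA$. Finally $|c_1|\leq C\|u-c_1\|\leq CA$, because $u$ has zero average.
\end{proof}

\section{The cohomological equation}

\subsection{A resolvent estimate}
Let $\mathrm m$ be the normalized Lebesgue measure on $\R/2\pi\Z$.

\begin{lemma}\label{lem:res}
Let $H$ and $H_1$ be separable complex Hilbert spaces. Let $W$ be a contraction of $H$, and let $B:H_1\to H$ be Hilbert--Schmidt. There is a measurable function $N:\R/2\pi\Z\to[0,\infty]$ such that
\[
\mathrm m\{N>L\}\leq 16e^2\,\|B\|_{HS}^2/L\qquad\text{for all }L>0,
\]
and such that $\|B^*g\|\leq N(t)\|h\|$ whenever $N(t)<\infty$ and $(1-e^{it}W)g=Bh$.
\end{lemma}

\begin{proof}
Let $R(z):=(1-zW)^{-1}$ for $|z|<1$, and fix $0<\rho<1$.

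\emph{Step 1: Kolmogorov's inequality.} For $x\in H$ put $\Phi(z):=\ip{R(z)x}{x}$. With $g=R(z)x$ we have $\operatorname{Re}\Phi(z)=\operatorname{Re}\ip{g}{g-zWg}\geq0$. The harmonic function $\operatorname{Re}\bigl(\Phi/(\Phi+L)\bigr)$ is therefore non-negative. It is at least $1/2$ where $|\Phi|\geq L$, and at most $\|x\|^2/L$ at the origin. By the mean value property,
\[
\mathrm m\{t\mid|\Phi(\rho e^{it})|\geq L\}\leq2\|x\|^2/L .
\]
Polarization for unit vectors, followed by scaling, gives
\begin{equation}\label{eq:scalar}
\mathrm m\{t\mid|\ip{R(\rho e^{it})x}{y}|>L\}\leq16\,\|x\|\,\|y\|/L .
\end{equation}

\emph{Step 2: randomization.} Let $E\subset H_1$ be finite dimensional, and let $T(t)$ be the compression of $B^*R(\rho e^{it})B$ to $E$. Let $\xi,\xi'$ be independent standard complex Gaussian vectors in $E$. A centered complex Gaussian variable has modulus at least its standard deviation with probability $e^{-1}$. So $\|T(t)\xi\|\geq\|T(t)\|$ with probability at least $e^{-1}$. Conditioning on $\xi$, we get $|\ip{T(t)\xi}{\xi'}|\geq\|T(t)\|$ with probability at least $e^{-2}$. By Fubini's theorem and \eqref{eq:scalar},
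\[
e^{-2}\,\mathrm m\{\|T(t)\|>L\}\leq\frac{16}{L}\,\mathbb E\bigl(\|B\xi\|\,\|B\xi'\|\bigr)\leq\frac{16}{L}\,\|B\|_{HS}^2 .
\]
Letting $E$ increase to $H_1$, we obtain the same bound for $\|B^*R(\rho e^{it})B\|$.

\emph{Step 3: the limit $\rho\to1$.} An eigenvector of a contraction with eigenvalue of modulus one is also an eigenvector of the adjoint. Such eigenvectors for distinct eigenvalues are thus orthogonal, and $1-e^{it}W$ is injective for all but countably many $t$. Set $N(t):=\infty$ for the exceptional $t$. For the others fix a sequence $\rho_j\to1$ and set
\[
N(t):=\liminf_{j\to\infty}\|B^*R(\rho_je^{it})B\| .
\]
Fatou's lemma gives the bound on $\mathrm m\{N>L\}$. If $(1-e^{it}W)g=Bh$, then
\[
R(\rho e^{it})Bh=g-(1-\rho)R(\rho e^{it})\,e^{it}Wg .
\]
For non-exceptional $t$ the last term tends to zero as $\rho\to1$, by the mean ergodic theorem for the contraction $e^{it}W$. Applying $B^*$ completes the proof.
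\end{proof}

\subsection{A priori estimates}
For $\sigma>n/2$ let $K_\sigma(\theta)\in[0,\infty]$ be the best constant in the inequality
\begin{equation}\label{eq:K}
|\nabla u|_{-\sigma}\leq K_\sigma(\theta)\,|X_\theta u|_\sigma,\qquad u\in C^\infty(M).
\end{equation}
It is non-increasing in $\sigma$, and it plays the role of a Diophantine constant. On a torus, \eqref{eq:K} implies the classical condition $|\xi\cdot\theta|\geq c\,|\xi|^{1-2\sigma}$ for non-zero vectors $\xi$ of the dual lattice.

\begin{theorem}\label{thm:K}
For every $\sigma>n/2$ the set $\{\theta\in S^{n-1}\mid K_\sigma(\theta)>L\}$ has measure $O(1/L)$. In particular, for almost all $\theta$ the constant $K_\sigma(\theta)$ is finite for all $\sigma>n/2$.
\end{theorem}

\begin{proof}
Fix a coordinate vector $a$. It suffices to bound the best constant $K(\theta)$ in $|X_au|_{-\sigma}\leq K(\theta)|X_\theta u|_\sigma$. The function $K$ is lower semicontinuous, hence measurable. Write
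\[
\theta=\cos\varphi\;a+\sin\varphi\;b,\qquad0<\varphi<\pi,
\]
where $b$ is a unit vector orthogonal to $a$. The measure of the sphere is $\sin^{n-2}\varphi\,d\varphi\,db$. So it is enough to prove the bound in the variable $\varphi$, uniformly in $b$.

Let $\partial^\pm:=X_a\pm iX_b$. By \eqref{eq:comm}, $\|\partial^+u\|=\|\partial^-u\|$ for all complex valued $u\in C^\infty(M)$. Hence $\partial^+u\mapsto\partial^-u$ is a well-defined isometry on the range of $\partial^+$. Extend it by continuity to the closure of this range, and by zero to the orthogonal complement. This gives a contraction $W$ of $L^2(M)$ such that
\[
(1+e^{2i\varphi}W)\,\partial^+u=\partial^+u+e^{2i\varphi}\partial^-u=2e^{i\varphi}X_\theta u .
\]
By Lemma \ref{lem:HS} we may apply Lemma \ref{lem:res} to the inclusion $B:\mathcal H^\sigma\to L^2(M)$, for which $\|B^*g\|=|g|_{-\sigma}$. For real $u$ we get
\[
|X_au|_{-\sigma}\leq|\partial^+u|_{-\sigma}\leq2N(2\varphi+\pi)\,|X_\theta u|_\sigma .
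\]
Thus $K(\theta)\leq2N(2\varphi+\pi)$. The bound on the distribution of $N$ depends only on $B$, so it is uniform in $b$.
\end{proof}

\begin{corollary}\label{cor:apriori}
Let $k,r,s$ be as in Theorem A1. Then $\sigma:=\min(s-k,\,k+1-r)$ exceeds $n/2$, and there is a constant $C$ independent of $\theta$ such that
\begin{equation}\label{eq:apriori}
|u|_r\leq C\,K_\sigma(\theta)\,|X_\theta u|_s
\end{equation}
for all $u\in C^\infty(M)$ of zero average.
\end{corollary}

\begin{proof}
Apply \eqref{eq:K} to $X^\alpha u$ for $|\alpha|\leq k$. Since $X_\theta$ commutes with $X^\alpha$, Lemma \ref{lem:poincare} gives $|u|_{k+1-\sigma}\leq CK_\sigma(\theta)|X_\theta u|_{k+\sigma}$. It remains to note that $r\leq k+1-\sigma$ and $k+\sigma\leq s$.
\end{proof}

\subsection{Distributional and smooth solutions}\label{ss:sol}
We call $u$ a solution of $X_\theta u=f$ if $\ip{u}{X_\theta v}=-\ip fv$ for all $v\in C^\infty(M)$.

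\begin{corollary}
For almost all $\theta$ and all $s>n$, the equation $X_\theta u=f$ has a solution $u\in H^{-s}(M)$ for every $f\in L^2(M)$ of zero average.
\end{corollary}

\begin{proof}
Take $r=0$ and $k=\lfloor n/2\rfloor$ in \eqref{eq:apriori}. The functional $X_\theta v\mapsto-\ip fv$ is then well defined and bounded for the norm $|\cdot|_s$. Extend it to $H^s(M)$.
\end{proof}

\begin{proof}[Proof of Theorem A1]
Let $C_{r,s}(\theta)$ be the constant $CK_\sigma(\theta)$ of \eqref{eq:apriori}. Its distribution is bounded by Theorem \ref{thm:K}. Assume that it is finite, and let $f\in H^s(M)$ be annihilated by $\mathcal I_\theta^s(M)$. By the Hahn--Banach theorem there are functions $v_j\in C^\infty(M)$ of zero average with $X_\theta v_j\to f$ in $H^s(M)$. By \eqref{eq:apriori} they converge in $H^r(M)$. The limit is a solution and satisfies the stated bound.

Now assume that $K_\sigma(\theta)<\infty$ for all $\sigma>n/2$. Let $f\in C^\infty(M)$ be annihilated by all invariant distributions. Choose $v_j$ of zero average with $|X_\theta v_j-f|_j\leq1/j$. By \eqref{eq:apriori} the sequence converges in every Sobolev norm, so its limit is a solution in $C^\infty(M)$.
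\end{proof}

To see that the exponent is optimal, let $M$ be a torus. By Dirichlet's theorem, for every $\theta$ the dual lattice contains infinitely many $\xi$ with $|\xi\cdot\theta|\leq C|\xi|^{1-n}$. The functions $u=\cos(2\pi\xi\cdot x)$ satisfy
\[
|u|_r\asymp|\xi|^r,\qquad|X_\theta u|_s\leq C|\xi|^{s+1-n}.
\]
For almost all $\theta$ solutions on the torus are unique up to constants, so the estimate of Theorem A1 fails if $s<r+n-1$. The same functions show that \eqref{eq:apriori} fails in this range on every branched cover of a torus.

\section{Invariant distributions}

In this section $n\geq3$ and $M$ has a singular ridge. Let $\Gamma\subset\R^n$ be the group generated by the gluing translations. It is isomorphic to $\Z^p$ for some $p$.

Assume that $\theta$ is parallel neither to a ridge nor to a non-zero vector of $\Gamma$. This excludes a null set of directions. We can then choose a plane $\Pi\ni\theta$ which is transverse to all ridges and satisfies $\Pi\cap\Gamma=\{0\}$. Indeed, as $n\geq3$, a second vector spanning $\Pi$ only has to avoid countably many proper subspaces. Let $(\theta,\theta')$ be an orthonormal basis of $\Pi$, and write $X:=X_\theta$ and $Y:=X_{\theta'}$.

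\subsection{Plane sections}
A $1$-form along the planes parallel to $\Pi$ is a pair of functions $\alpha=(a,b)$. We set $Dv:=(Xv,Yv)$ and
\[
\Omega(\alpha,\alpha'):=\int_M(ab'-ba') .
\]
Let $\mathcal Z$ be the space of pairs $(a,b)$ in $C_c^\infty(M\setminus\Sigma)$ which are closed, that is, $Xb=Ya$. For $\alpha\in\mathcal Z$ and Lipschitz $v$, integration by parts gives $\Omega(\alpha,Dv)=0$. Together with \eqref{eq:comm} this yields
\begin{equation}\label{eq:omega}
\Omega(\alpha,\alpha')=\Omega(\alpha-Dv,\ \alpha'-Dv')
\end{equation}
for all $\alpha,\alpha'\in\mathcal Z$ and all Lipschitz functions $v,v'$.

\begin{lemma}\label{lem:handle}
For every $N\in\N$, the space $\mathcal Z$ has a subspace of dimension $2N$ on which $\Omega$ is non-degenerate.
\end{lemma}

\begin{proof}
\emph{Step 1: a family of surfaces.} Let $\Lambda\subset\Gamma\simeq\Z^p$ be a cube with $R^p$ elements. Take the disjoint union of the polytopes $P_j+\gamma$ with $\gamma\in\Lambda$. If the facet $F$ of $P_j$ is paired with the facet $F+\tau$ of $P_{j'}$, then $F+\gamma$ is a facet of both $P_j+\gamma$ and $P_{j'}+\gamma-\tau$. Glue these two copies along it whenever $\gamma$ and $\gamma-\tau$ both lie in $\Lambda$. Only $O(R^{p-1})$ facets remain unglued.

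For almost all $y\in\Pi^\perp$ the plane $y+\Pi$ misses all faces of codimension at least three. By transversality it then meets each polytope in a non-degenerate convex polygon, or not at all. The gluings assemble these polygons into a compact oriented flat surface $S_y$ with boundary, possibly disconnected. An interior vertex lying on a ridge of angle $2\pi m$ has cone angle $2\pi m$, because a transverse section preserves the winding number.

\emph{Step 2: some $S_y$ has a handle.} Let $E(y)$ be the number of boundary sides of $S_y$. Let $V(y)$ be the number of interior vertices of angle at least $4\pi$, and $g(y)$ the sum of the genera of the components. There are $E(y)$ boundary vertices and at most $E(y)$ boundary circles. By the Gauss--Bonnet formula,
\[
-2g(y)-E(y)\leq\chi(S_y)\leq-V(y)+\tfrac12E(y),
\]
so that $2g(y)\geq V(y)-\frac32E(y)$.

We integrate over $\Pi^\perp$. Each unglued facet contributes the volume of its projection to the integral of $E$. Hence $\int E(y)\,dy=O(R^{p-1})$. On the other hand, fix a singular ridge. Its projection has positive volume, by transversality. For all but $O(R^{p-1})$ elements $\gamma\in\Lambda$, its translate by $\gamma$ is surrounded by a full cycle of glued polytopes. Hence $\int V(y)\,dy\geq cR^p$ for large $R$, with $c>0$. It follows that $g(y)>0$ for some $R$ and some $y$.

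\emph{Step 3: thickening.} Let $S$ be this surface with its boundary and vertices removed. It contains two closed curves with intersection number one. Their Poincar\'e duals are closed $1$-forms $\beta,\beta'$ with compact support in $S$ and $\int_S\beta\wedge\beta'=1$.

The natural map $\iota:S\to M\setminus\Sigma$ is injective. Indeed, two points with the same image lie in copies $P_j+\gamma$ and $P_j+\gamma'$ with $\gamma-\gamma'\in\Pi\cap\Gamma=\{0\}$. Hence there are a neighbourhood $U\subset S$ of the supports and a small ball $U'\subset\Pi^\perp$ about the origin such that $(x,z)\mapsto\iota(x)+z$ embeds $U\times U'$ in $M\setminus\Sigma$. This embedding is a translation in charts.

Let $\phi_1,\dots,\phi_N\in C_c^\infty(U')$ be orthonormal. The forms $\alpha_i:=\phi_i(z)\beta$ and $\alpha_i':=\phi_i(z)\beta'$ belong to $\mathcal Z$. They satisfy $\Omega(\alpha_i,\alpha_j)=\Omega(\alpha_i',\alpha_j')=0$ and $\Omega(\alpha_i,\alpha'_j)=\delta_{ij}$.
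\end{proof}

\subsection{Isotropy of coboundaries}\label{ss:iso}

\begin{lemma}\label{lem:iso}
Let $\alpha=(a,b)$ and $\alpha'=(a',b')$ belong to $\mathcal Z$. Then $\Omega(\alpha,\alpha')=0$ in each of the following cases:
\begin{enumerate}
\item $K_s(\theta)<\infty$, and $a,a'$ lie in the closure of $XC^\infty(M)$ in $H^s(M)$;
\item $a=Xu$ and $a'=Xu'$ for continuous functions $u,u'$ on $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose smooth $v_j,v_j'$ with $Xv_j\to a$ and $Xv_j'\to a'$ in $H^s(M)$. By \eqref{eq:K} the norms $|Yv_j|_{-s}$ and $|Yv_j'|_{-s}$ are bounded. By \eqref{eq:omega},
\[
|\Omega(\alpha,\alpha')|\leq|a-Xv_j|_s\,|b'-Yv_j'|_{-s}+|b-Yv_j|_{-s}\,|a'-Xv_j'|_s\longrightarrow0 .
\]

(2) Let $\omega$ be a common modulus of continuity of $u$ and $u'$, and let $\delta>0$ be small. On the set $\{d>\delta\}$ we can mollify $u$ at scale $\delta$ in the flat charts. The resulting function $u_1$ satisfies
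\[
|u_1-u|\leq\omega(\delta),\qquad|\nabla u_1|\leq C\omega(\delta)/\delta,\qquad|Xu_1-a|\leq C\delta .
\]
The function
\[
u_2(x):=\inf_{x'\in M}\Bigl(u(x')+\frac{\omega(\delta)}{\delta}\operatorname{dist}(x,x')\Bigr)
\]
is Lipschitz on all of $M$ with constant $\omega(\delta)/\delta$. Since $M$ is a length space, $|u_2-u|\leq\omega(\delta)$.

Let $\chi$ be a $1/\delta$-Lipschitz cut-off function, equal to $0$ on $\{d\leq2\delta\}$ and to $1$ on $\{d\geq3\delta\}$. Put $v:=\chi u_1+(1-\chi)u_2$, and define $v'$ from $u'$ in the same way. Let $A:=1+\omega(\delta)/\delta$. The forms $\alpha-Dv$ and $\alpha'-Dv'$ are bounded by $CA$ everywhere. On $\{d>3\delta\}$ their first components are bounded by $C\delta$. By \eqref{eq:omega} and \eqref{eq:tube},
\[
|\Omega(\alpha,\alpha')|\leq C(\delta A+\delta^2A^2),
\]
and $\delta A=\delta+\omega(\delta)\to0$ as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem A2]
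By Theorem \ref{thm:K} we may assume that $K_s(\theta)<\infty$ for all $s>n/2$. Let $\mathcal C$ be either the closure of $XC^\infty(M)$ in $H^s(M)$, or the space of smooth functions with a continuous solution. Let $\mathcal Z_N$ be the subspace given by Lemma \ref{lem:handle}. By Lemma \ref{lem:iso}, the pairs $(a,b)\in\mathcal Z_N$ with $a\in\mathcal C$ form an isotropic subspace, of dimension at most $N$. So the first components of elements of $\mathcal Z_N$ span a space of dimension at least $N$ modulo $\mathcal C$. As $N$ is arbitrary, $\mathcal C$ has infinite codimension. This proves (2). It also proves (1), since in the first case $\mathcal I^s_\theta(M)$ is the annihilator of $\mathcal C$.
\end{proof}

\section{Irrational billiards}

\subsection{The frame space}\label{ss:frames}
Let $P$ be a convex polytope with group $G$. We give $P\times G$ the product of the Lebesgue and Haar measures. For $a\in\R^n$ let
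\[
X_aw(x,g):=(ga)\cdot\nabla_xw(x,g).
\]
Let $\mathcal S$ be the space of smooth complex functions $w$ on $P\times G$ such that
\[
X^\alpha w(x,\rho_Fg)=X^\alpha w(x,g)
\]
for all multi-indices $\alpha$, all facets $F$, all $x\in F$ and all $g\in G$. A function $u$ on $P\times G\theta$ is called \emph{smooth} if its lift $\tilde u(x,g):=u(x,g\theta)$ belongs to $\mathcal S$. The billiard generator lifts to $X_\theta$. We write $|\cdot|_k$ for the usual Sobolev norms on $P\times G\theta$. If $G$ is finite, then $P\times G$ is the unfolding $M$ of $P$ and $\mathcal S$ is the complexification of $C^\infty(M)$.

The operators $X_a$ commute and are skew-symmetric on $\mathcal S$. Indeed, the boundary term on a facet $F$ with normal $\nu$ contains the factor $ga\cdot\nu$, which changes sign under $g\mapsto\rho_Fg$. So \eqref{eq:comm} holds on $\mathcal S$.

Right translations of $G$ preserve $\mathcal S$. In the cases below $G$ contains the rotations of the plane spanned by $e_1,e_2$. Let $V$ be the generator of their right action, and write $X:=X_{e_1}$ and $Y:=X_{e_2}$. Then $V$ is skew-symmetric and
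\begin{equation}\label{eq:brackets}
[V,X]=Y,\qquad[V,Y]=-X .
\end{equation}
As in \S\ref{ss:sol}, stability follows once each Sobolev norm of a smooth function of zero average is bounded by some Sobolev norm of its derivative along the flow.

\subsection{The generic case}\label{ss:dense}
We use the following consequence of the Solovay--Kitaev argument (see \cite[Appendix A]{Do} and \cite{Va}). If finitely many rotations $\gamma_i$ generate a dense subgroup of $SO(n)$, $n\geq3$, then there are $c,A>0$ such that
\begin{equation}\label{eq:gap}
\max_i\|\phi\circ\gamma_i-\phi\|\geq c\,(\log(1+l))^{-A}\,\|\phi\|
\end{equation}
for every spherical harmonic $\phi$ of degree $l\geq1$.

\begin{proof}[Proof of Theorem B1]
Take $\theta=e_1$ and let $f:=v\cdot\nabla_xu$.

\emph{Step 1: one plane of rotation.} Let $w\in\mathcal S$ and $h:=Xw$. Expand $w=\sum w_m$ with $Vw_m=imw_m$, and likewise $h$. By \eqref{eq:brackets} the operators $\eta_\pm:=(X\mp iY)/2$ shift the index by $\pm1$, so
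\[
h_m=\eta_+w_{m-1}+\eta_-w_{m+1}.
\]
By \eqref{eq:comm}, $c_m:=\|\eta_+w_m\|=\|\eta_-w_m\|$. Hence $|c_{m-1}-c_{m+1}|\leq\|h_m\|$. As $c_m\to0$ for $m\to\pm\infty$, we get $c_m\leq\sum_{|l|>|m|}\|h_l\|$. Hardy's inequality for series now gives, for all $j\in\N$,
\[
\|V^jYw\|\leq C_j\bigl(\|h\|+\|V^{j+1}h\|\bigr).
\]
We apply this to the functions $X^\beta\tilde u$. Each $\partial_x^\alpha$ is a combination of the $X^\beta$ with $|\beta|=|\alpha|$, with smooth coefficients depending only on $g$. Therefore
\begin{equation}\label{eq:VY}
\|V^jY\partial_x^\alpha\tilde u\|\leq C\,|f|_{j+|\alpha|+1}.
\end{equation}

\emph{Step 2: the spatial gradient.} For fixed $x$, let $\xi(v)$ be the part of $\nabla_x\partial^\alpha_xu(x,v)$ orthogonal to $v$. It is a $1$-form on the sphere, and
\[
Y\partial_x^\alpha\tilde u(x,g)=\xi(ge_1)\cdot ge_2 .
\]
Along the flow of $V$ the point $ge_1$ describes a great circle with velocity $ge_2$. So $V^jY\partial_x^\alpha\tilde u$ is the covariant derivative $\nabla^j\xi$ evaluated on $(ge_2,\dots,ge_2)$. Its norm in $L^2(G)$ is equivalent to the $L^2$ norm of the symmetrization $\operatorname{Sym}\nabla^j\xi$.

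At a covector $\zeta\neq0$, the symbol of $\operatorname{Sym}\nabla^j$ sends $\xi$ to the polynomial $b\mapsto(\zeta\cdot b)^j(\xi\cdot b)$. It is injective, so the elliptic estimate on the sphere gives
\[
\|\xi\|_{H^j}\leq C\bigl(\|\operatorname{Sym}\nabla^j\xi\|+\|\xi\|\bigr).
\]
We integrate in $x$, use \eqref{eq:VY}, and note that $\nabla_x\partial_x^\alpha u=\xi+(\partial_x^\alpha f)\,v$. This yields
\begin{equation}\label{eq:grad}
|\nabla_xu|_k\leq C_k\,|f|_{k+1}\qquad\text{for all }k\in\N .
\end{equation}

\emph{Step 3: the spatial mean.} Let $\bar u(v)$ be the mean of $u(\cdot,v)$ over $P$. By the Poincar\'e inequality, $|u-\bar u|_k\leq C|\nabla_xu|_k$. The mean of $u$ over a facet $F$ is invariant under $\rho_F$. Hence, by the trace theorem and \eqref{eq:grad},
\[
\|\bar u\circ\rho_F-\bar u\|_{H^{k+1}(S^{n-1})}\leq C|\nabla_xu|_{k+1}\leq C|f|_{k+2}.
\]
The products $\rho_F\rho_{F'}$ generate a dense subgroup of $SO(n)$, and $\bar u$ has zero average. Applying \eqref{eq:gap} to each spherical harmonic component of $\bar u$, we conclude that $\|\bar u\|_{H^k}\leq C|f|_{k+2}$.
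\end{proof}

\subsection{Prisms}\label{ss:prisms}

\begin{lemma}\label{lem:twisted}
Let $Q$ be a convex polygon with an angle outside $\pi\mathbb Q$, and let $\lambda_0>0$. For every $k\in\N$ there are $C,N$ such that
\[
|u|_k\leq C(1+|\lambda|)^N\,|(X+i\lambda)u|_N
\]
for all $u\in\mathcal S$ on $Q\times O(2)$ and all real $\lambda$ with $|\lambda|\geq\lambda_0$. The same holds for $\lambda=0$ if $u$ has zero average.
\end{lemma}

\begin{proof}
Let $L:=X+i\lambda$. We write $\|w\|_{(j)}:=\sum_{|\alpha|\leq j}\|X^\alpha w\|$. The symbol $\lesssim$ allows factors polynomial in $|\lambda|$.

\emph{Step 1.} We claim that for $j\geq1$ and $w\in\mathcal S$, of zero average if $\lambda=0$,
\begin{equation}\label{eq:pin}
\|w\|_{(j+1)}\lesssim A:=\|Lw\|_{(j)}+\|Yw\|_{(j)} .
\end{equation}
Place the irrational vertex at the origin. The reflections in the two sides through it generate a dense subgroup of $O(2)$, so $w(0,\cdot)$ is a constant $c$. Let $v:=ge_1$ and $\hat w:=e^{i\lambda x\cdot v}w$. Then $X\hat w=e^{i\lambda x\cdot v}Lw$ and $Y\hat w=e^{i\lambda x\cdot v}Yw$. Since $H^2(Q)\subset C^0(Q)$, the Poincar\'e inequality gives $\|\hat w-c\|_{(j+1)}\lesssim A$.

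It remains to bound $c$. If $\lambda=0$ we use the zero average. Otherwise choose a point $x$ on a side $F$ whose line misses the origin, so that $\rho_Fx\neq x$. The identity $w(x,\rho_Fg)=w(x,g)$ gives
\[
|c|\;\bigl\|1-e^{i\lambda(x-\rho_Fx)\cdot v}\bigr\|_{L^2(O(2))}\lesssim A .
\]
The norm on the left is positive for $\lambda\neq0$ and has a positive limit at infinity. So it is bounded below for $|\lambda|\geq\lambda_0$, which proves \eqref{eq:pin}.

\emph{Step 2.} For $w\in\mathcal S$ and $h:=Lw$ we have the Pestov identity
\begin{equation}\label{eq:pestov}
\|Yw\|^2=2\operatorname{Re}\ip{Vh}{Yw}-\ip{Xw}{h}.
\end{equation}
Indeed $Yw=Vh-LVw$ by \eqref{eq:brackets}, and
\[
\ip{LVw}{Yw}=\ip{YVw}{h}=\ip{VYw+Xw}{h}=-\ip{Yw}{Vh}+\ip{Xw}{h}.
\]

\emph{Step 3.} Let $f:=Lu$. Call a function \emph{controlled} if its $L^2$ norm is $\lesssim|f|_N$ for some $N$, uniformly in $u$. We show by induction on $k\geq0$ that $X^\alpha V^ku$ is controlled for all $\alpha$. This implies the lemma.

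Let $w:=X^\alpha V^ku$ and $h:=Lw$. By \eqref{eq:brackets},
\[
h=X^\alpha V^kf-k\,X^\alpha YV^{k-1}u+\cdots,
\]
where the omitted terms are multiples of $X^\beta V^lu$ with $l\leq k-2$. For $k=0$ only the first term is present. By the induction hypothesis, both $h$ and $Vh+kYw$ are controlled. Hence \eqref{eq:pestov} gives
\[
(1+2k)\|Yw\|^2\lesssim|f|_N\bigl(\|Yw\|+\|Xw\|\bigr).
\]
We sum over $|\alpha|\leq j$ and apply \eqref{eq:pin} to $V^ku$, which has zero average if $\lambda=0$. This gives
\[
\|V^ku\|_{(j+1)}\lesssim|f|_N+\bigl(|f|_N\,\|V^ku\|_{(j+1)}\bigr)^{1/2}.
\]
Therefore $\|V^ku\|_{(j+1)}\lesssim|f|_N$, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem B2]
If $G$ is finite, almost every $\theta$ has trivial stabilizer. Then $P\times G\theta$ is the unfolding of $P$, and Theorem A1 applies. If $G=O(3)$, Theorem B1 applies.

Otherwise the identity component of $G$ is the group of rotations about an axis, and $G$ preserves this axis. Each facet is then parallel or perpendicular to the axis, so $P=Q\times[0,\ell]$. As $G$ is infinite, the polygon $Q$ has an angle outside $\pi\mathbb Q$.

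Let $\theta=(\theta',\theta_3)$ with $\theta'\neq0$ and $\theta_3\neq0$. Unfold the interval $[0,\ell]$ to the circle $\R/2\ell\Z$, and expand in Fourier series along this circle. On the mode of index $j$ the billiard generator acts as
\[
|\theta'|\,(X+i\lambda_j),\qquad\lambda_j=\frac{\pi j\,\theta_3}{\ell\,|\theta'|}.
\]
Apply Lemma \ref{lem:twisted} to each mode and sum. The factors $(1+|\lambda_j|)^N$ cost finitely many derivatives along the circle. This gives the a priori estimates which imply stability.
\end{proof}

\begin{thebibliography}{BCY2}

\bibitem[AH]{AH} J. A. \'Alvarez L\'opez and G. Hector, \emph{The dimension of the leafwise reduced cohomology}, Amer. J. Math. 123 (2001), 607--646.

\bibitem[BCY1]{BCY1} J. Beck, W. W. L. Chen and Y. Yang, \emph{Uniformity of geodesic flow in non-integrable 3-manifolds}, arXiv:2403.19958.

\bibitem[BCY2]{BCY2} J. Beck, W. W. L. Chen and Y. Yang, \emph{Billiards in polyhedra: a method to convert 2-dimensional uniformity to 3-dimensional uniformity}, arXiv:2403.19954.

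\bibitem[BE]{BE} M. Sh. Birman and S. B. Entina, \emph{The stationary method in the abstract theory of scattering}, Izv. Akad. Nauk SSSR Ser. Mat. 31 (1967), 401--430.

\bibitem[CE]{CE} J. Chaika and A. Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015), 1--23.

\bibitem[CM]{CM} M. Costabel and A. McIntosh, \emph{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. 265 (2010), 297--320.

\bibitem[Do]{Do} D. Dolgopyat, \emph{On mixing properties of compact group extensions of hyperbolic systems}, Israel J. Math. 130 (2002), 157--205.

\bibitem[FGL]{FGL} F. Faure, S. Gou\"ezel and E. Lanneau, \emph{Ruelle spectrum of linear pseudo-Anosov maps}, J. \'Ec. polytech. Math. 6 (2019), 811--877.

\bibitem[F97]{F97} G. Forni, \emph{Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus}, Ann. of Math. 146 (1997), 295--344.

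\bibitem[F07]{F07} G. Forni, \emph{Sobolev regularity of solutions of the cohomological equation}, arXiv:0707.0940; Ergodic Theory Dynam. Systems 41 (2021), 685--789.

\bibitem[F20]{F20} G. Forni, \emph{Twisted cohomological equations for translation flows}, arXiv:2007.04084.

\bibitem[FMM]{FMM} G. Forni, S. Marmi and C. Matheus, \emph{Cohomological equation and local conjugacy class of Diophantine interval exchange maps}, arXiv:1712.02509.

\bibitem[FM]{FM} G. Forni and N. Moll, \emph{Cohomological equation for geodesic flows on flat surfaces}, arXiv:2510.18128.

\bibitem[GK]{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980), 301--312.

\bibitem[Ka]{Ka} A. Katok, with E. A. Robinson, Jr., \emph{Cocycles, cohomology and combinatorial constructions in ergodic theory}, Proc. Sympos. Pure Math. 69 (2001), 107--173.

\bibitem[MMY]{MMY} S. Marmi, P. Moussa and J.-C. Yoccoz, \emph{The cohomological equation for Roth-type interval exchange maps}, J. Amer. Math. Soc. 18 (2005), 823--872.

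\bibitem[MUY]{MUY} S. Marmi, C. Ulcigrai and J.-C. Yoccoz, \emph{On Roth type conditions, duality and central Birkhoff sums for i.e.m.}, arXiv:1901.09191.

\bibitem[MY]{MY} S. Marmi and J.-C. Yoccoz, \emph{H\"older regularity of the solutions of the cohomological equation for Roth type interval exchange maps}, Comm. Math. Phys. 344 (2016), 117--139.

\bibitem[Na]{Na} S. N. Naboko, \emph{On the boundary values of analytic operator-valued functions with positive imaginary parts}, Zap. Nauchn. Sem. LOMI 157 (1987), 55--69.

\bibitem[PSU]{PSU} G. P. Paternain, M. Salo and G. Uhlmann, \emph{Invariant distributions, Beurling transforms and tensor tomography in higher dimensions}, Math. Ann. 363 (2015), 305--362.

\bibitem[Va]{Va} P. P. Varj\'u, \emph{Random walks in compact groups}, Doc. Math. 18 (2013), 1137--1175.

\end{thebibliography}

\end{document}
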